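\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\Ren}{\mathcal R}
\newcommand{\sv}{\mathsf v}
\newcommand{\sq}{\mathsf q}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title{Exponential convergence of neutral renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

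\begin{abstract}
We prove that the sector renormalizations of neutral quadratic polynomials converge exponentially fast, at a rate independent of the rotation number. Any two forward towers with the same combinatorics, parabolic enrichments included, are $C\lambda^n$-close at level $n$ after a conformal change of coordinates. The conjugacy between Mother Hedgehogs is $C^{1+\alpha}$-conformal at the critical value, with a universal $\alpha$. We also prove uniform hyperbolicity to first order, and deduce that the full renormalization horseshoe is a H\"older image of the shift. This strengthens the Rigidity Theorem of Dudko, Lim and Lyubich.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Prologue}

A renormalization theory in dimension one is usually built in three stages. A priori bounds show that the small-scale pictures form a precompact family. Rigidity shows that each limiting picture is determined by its combinatorics. The last stage supplies a rate at which the initial map is forgotten, and this rate turns universality into smoothness of conjugacies. For the Neutral Family
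\[
f_\theta(z)=e^{2\pi i\theta}z+z^2,
\]
the first stage is due to Dudko and Lyubich \cite{DLy22,DLy26}, and the second to Dudko, Lim and Lyubich \cite{DLL}. This paper supplies the rate.

\section{Introduction}

We recall the setting in \S\ref{ss:towers}. Theorems \ref{A} and \ref{B} in \S\ref{ss:main} concern the dependence of a renormalization on its past. Theorem \ref{C} in \S\ref{ss:hyp} concerns arbitrary infinitesimal perturbations and the dependence on the future. Earlier work is discussed in \S\ref{ss:history}.

\subsection{Renormalization towers}\label{ss:towers}
Let $\theta\in(-\frac12,\frac12)$ be irrational. Define $\theta_n$ in the same interval by $\theta_0=\theta$ and $\theta_{n+1}\equiv-1/\theta_n$ modulo $1$. Put $\ell_n=|\theta_0\cdots\theta_n|$ and $\ell_{-1}=1$. The return times $q_n$, written $q_{[n]}$ in \cite{DLL}, satisfy $q_n\theta\equiv\ell_{n-1}\theta_n$ modulo $1$. We write $f^{[n]}=f^{q_n}$ for $f=f_\theta$.

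The \emph{Mother Hedgehog} $H=H_\theta$ is the filled postcritical set. The map $f\colon H\to H$ is a homeomorphism, and $H$ contains a bi-infinite orbit $(v_k)_{k\in\Z}$ in which $v_0$ is the critical value. By \cite{DLy26}, there are nested sectors $S^n\ni v_0$ with vertex at $0$. Gluing the sides of $S^n$ by $f^{[n-1]}$ gives a chart $\phi_n\colon S^n\to\D$, in which $f^{[n]}$ becomes the \emph{sector renormalization} $\Ren^nf$.

A \emph{forward tower} $\mathbf f=\langle f_n\rangle_{n\ge0}$ is a limit of sequences $\langle\Ren^{m+n}f_\theta\rangle_{n\ge0}$. It has Mother Hedgehogs $H_n(\mathbf f)$. Its \emph{combinatorics} is the limit of the sequences $(\operatorname{sign}\theta_{m+n},\lfloor1/|\theta_{m+n}|\rfloor)_n$, where the digit $\infty$ records a parabolic enrichment. The main theorem of \cite{DLL} says that two \emph{bi-infinite} towers with the same combinatorics are conformally conjugate near their Mother Hedgehogs. It gives no rate of convergence.

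\subsection{Exponential convergence}\label{ss:main}
In Theorems \ref{A} and \ref{B}, the constants $C,n_0,\epsilon,\alpha>0$ and $\lambda<1$ are universal.

\begin{thmx}[Exponential convergence of forward towers]\label{A}
Let $\mathbf f$ and $\mathbf g$ be forward towers with the same combinatorics, and let $n\ge n_0$.
\begin{enumerate}
\item There is a $(1+C\lambda^n)$-quasiconformal embedding of the $\epsilon$-neighborhood of $H_n(\mathbf f)$ that maps $H_n(\mathbf f)$ onto $H_n(\mathbf g)$. On $H_n(\mathbf f)$, it conjugates $f_n$ and its pre-renormalizations to $g_n$ and its pre-renormalizations.
\item There is a conformal embedding $\Lambda_n$ of the same neighborhood such that
\[
|g_n\circ\Lambda_n-\Lambda_n\circ f_n|\le C\lambda^n
\]
on the $\epsilon/C$-neighborhood of $H_n(\mathbf f)$.
\end{enumerate}
\end{thmx}

For bi-infinite towers one can start arbitrarily far in the past, and (1) reduces to the rigidity theorem of \cite{DLL}.

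To state the result in the dynamical plane, put
\[
u_n(z)=\frac{z-v_0}{v_{q_n}-v_0},\qquad f^\#_{\theta,n}=u_n\circ f_\theta^{[n]}\circ u_n^{-1}.
\]

\begin{thmx}[Uniform $C^{1+\alpha}$ rigidity]\label{B}
Suppose that $\theta_m=\theta'_{m'}$. Use the coordinate $u_m$ for $f_\theta$ and the analogous coordinate at level $m'$ for $f_{\theta'}$. There is a quasiconformal embedding $h$ of $D(0,\epsilon)$, fixing $0$ and sending $H_\theta\cap D(0,\epsilon)$ into $H_{\theta'}$, such that for $n\ge1$
\[
h\circ f_\theta^{[m+n]}=f_{\theta'}^{[m'+n]}\circ h
\]
on $H_\theta$ wherever both sides are defined. It satisfies
\[
|\mu_h(z)|\le C|z|^\alpha,\qquad h(z)=h'(0)\,z\,\big(1+O(|z|^\alpha)\big),\qquad |h'(0)|\asymp1 .
\]
Moreover, $|f^\#_{\theta,m+n}-f^\#_{\theta',m'+n}|\le C\lambda^n$ on $D(0,\epsilon)$ for $n\ge n_0$.
\end{thmx}

No arithmetic condition is imposed. In particular, both maps may be Cremer.

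\subsection{Hyperbolicity to first order}\label{ss:hyp}
The method also applies to perturbations that are not known to have a priori bounds.

\begin{thmx}[Infinitesimal hyperbolicity]\label{C}
Let $n\ge n_0$ and $F=\Ren^nf_\theta$.
\begin{enumerate}
\item For every $r>0$ there are $C,k_0$ and $\lambda<1$, depending only on $r$, with the following property. Let $\xi$ be holomorphic on the $r$-neighborhood of $H(F)$, with $|\xi|\le1$ and $\xi(z)=O(z^2)$. Let $w_j(t)$ be the $j$-th iterate of the critical value under $F\circ(\mathrm{id}+t\xi)$. If $k\ge k_0$, $p=q_k(\theta_n)$, and $|w_j-w_0|\le|w_p-w_0|$ at $t=0$, then
\[
\left|\frac{d}{dt}\Big|_{t=0}\frac{w_j-w_0}{w_p-w_0}\right|\le C\lambda^k .
\]
\item Keep the first $n$ branches of $\theta\mapsto-1/\theta$ fixed, and regard $\theta$ as a function of $\theta_n$. Then $|\partial f^\#_{\theta,n}/\partial\theta_n|\le C$ on $D(0,\epsilon)$, with universal $C$ and $\epsilon$.
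\end{enumerate}
\end{thmx}

A \emph{neutral cascade} $\mathbf F$ is a limit of the iterates of $f_{\theta^{(k)}}$, rescaled about the critical value at levels $n_k\to\infty$ \cite[\S6.1]{DLL}. Its combinatorics is indexed by $\Z$. We normalize it so that $\mathbf F^{[0]}=\lim f^\#_{\theta^{(k)},n_k}$.

\begin{corx}[H\"older horseshoe]\label{D}
If the combinatorics of two neutral cascades agree at all indices $|n|\le N$, then $|\mathbf F^{[0]}-\mathbf G^{[0]}|\le C\lambda^N$ on $D(0,\epsilon)$, with universal constants.
\end{corx}

\begin{remark}[What is not proved]
The program in \cite[\S12]{DLL} asks for uniform hyperbolicity of an analytic cylinder renormalization operator on a Banach neighborhood of the horseshoe. We do not construct such an operator, and we do not prove that all nearby maps with the same multiplier are infinitely renormalizable. Theorem \ref{A} gives the nonlinear contraction for all towers. Theorem \ref{C} treats all other directions, but only to first order. The qualitative rigidity theorem of \cite{DLL} is an input to Theorems \ref{A} and \ref{B}.
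\end{remark}

\subsection{Historical remarks}\label{ss:history}

\subsubsection{Neutral maps}
For bounded type, McMullen \cite{McM98} proved $C^{1+\alpha}$ rigidity and exponential convergence, with constants that depend on the bound for the digits. His proof uses that the preimages of the Siegel disk fill most of the area near its boundary. Hyperbolicity at periodic combinatorics is due to Dudko, Lyubich and Selinger \cite{DLS}. For sufficiently high type, it is due to Inou and Shishikura \cite{IS}. These results do not cover rotation numbers that mix small digits with unbounded ones.

\subsubsection{Other renormalization theories}
Theorem \ref{B} is the neutral analog of a theorem of Khmelev and Yampolsky \cite{KY06} on critical circle maps, which extends work of de Faria and de Melo \cite{dFdM00}. For unimodal maps, see \cite{McM96,AL11}. All these proofs rely on a quasiconformal conjugacy defined on a complex neighborhood. For forward neutral towers, a uniform conjugacy of this kind is not expected to exist \cite[\S1.2]{DLL}, and we do not use one.

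\subsubsection{Borrowed ideas}
The principle that non-linearity at many scales forces exponential decay is McMullen's inflexibility \cite{McM96}. An $L^2$ version for hyperbolic $3$-manifolds with thin parts is due to Brock and Bromberg \cite{BB11}. Our version is a weighted martingale inequality on a random dyadic grid, a device taken from \cite{NTV03}. Lemma \ref{lem:nonlin} adapts a construction in \cite[\S8.3]{DLL}. Pushing forward quadratic differentials goes back to Thurston. Section \ref{sec:lin} linearizes the anti-renormalization surgery of Yoccoz \cite{Yoc95}.

\section{Outline, notations, and conventions}

\subsection{Summary of the main steps}
We compare two polynomials through the conjugacy $\varphi$ between their external circle maps. Let $\omega_n$ measure the deviation of $\varphi$ from a linear map near the critical point, at levels $n$ and deeper. Rigidity gives $\omega_n\to0$, and we prove that
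\begin{equation}\label{eq:rec}
\omega_j\le C\omega_n^{9/5}+C\lambda^{j-n}\qquad(j\ge n).
\end{equation}
This forces exponential decay.

Section \ref{sec:ext} describes the dynamics outside a cone at the critical point. Section \ref{sec:infl} shows that the sum of all pullbacks of a Beltrami differential supported in the cone is bounded in a weak sense, and decays at deeper levels. Section \ref{sec:conj} extends $\varphi$ to a map of dilatation $O(\omega_n^{9/10})$ that is an exact conjugacy outside the cone. Section \ref{sec:exp} shows that the defect inside the cone acts only to second order, which gives \eqref{eq:rec}. Section \ref{sec:lin} proves Theorem \ref{C} and Corollary \ref{D}.

\subsection{Conventions}
The letters $C,L,\epsilon$ and $\lambda<1$ denote positive universal constants that may change from line to line. The words \emph{bounded} and \emph{definite} and the symbols $O$ and $\asymp$ refer to such constants. They may also depend on a cone angle once it has been fixed. For $z$ in the upper half-plane $\HH$ we write $z=x+iy$. Distances $d$ and norms $\|Df\|$ are hyperbolic. The Beltrami coefficient of $h$ is $\mu_h$.

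Except in limiting arguments, $\theta$ is \emph{eventually golden mean}. Then $H$ is the closure of the Siegel disk $Z$ and is a quasidisk \cite{Dou87}, and the Julia set has zero area \cite{Pet96}. All estimates will be independent of $\theta$.

\section{External coordinates}\label{sec:ext}

We state the known bounds in \S\ref{ss:bounds}. From them we deduce that the level of an orbit changes only at visits to a cone, and that the dynamics is definitely non-linear near every point of this cone.

\subsection{A priori bounds}\label{ss:bounds}
Let $c=v_{-1}$ be the critical point and $\Omega=\C\setminus H$. Let $\Pi\colon\HH\to\Omega$ be the universal covering with $\Pi(z+1)=\Pi(z)$ and boundary value $\Pi(0)=c$. We identify objects on $\Omega$ with periodic objects on $\HH$, and take orbits modulo $1$. On $\R$, the map $f$ lifts to a homeomorphism $T$; put $\sv=T(0)$. The \emph{combinatorial coordinate} $\vartheta$, with $\vartheta(0)=0$, conjugates $T$ to the translation by $\theta$.

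Every inverse branch of $f^k$ lifts to a univalent self-map of $\HH$. If an interval $I$ contains no critical value of $T^k$, one of these branches equals $T^{-k}$ on $I$. It extends by reflection to $(\C\setminus\R)\cup I$.

The critical points of $T^{q_n}$ cut $\R$ into \emph{tiles of level $n$}. Their combinatorial lengths lie between $\ell_{n-1}/2$ and $3\ell_{n-1}/2$. Let $I_n(x)$ be the Euclidean length of a tile containing $x$, and put
\begin{gather*}
r_n=I_n(0),\qquad \rho_n=|f^{[n]}(c)-c|=|v_{q_n}-v_0|^{1/2},\\
B_n=\HH\cap D(0,r_n),\qquad B_n^\sv=\HH\cap D(\sv,I_n(\sv)),\\
\angle z=\frac{y}{\dist(z,\Z)},\qquad \K_\tau=\{\angle z\ge\tau\}.
\end{gather*}
We use the following results of \cite{DLy22,DLy26,DLi26,DLL}. References in parentheses are to \cite{DLL}.

\begin{itemize}
\item[(B1)] \emph{Real Bounds} (\S4.2). Adjacent tiles are comparable. A tile $I$ consists of $k\ge2$ tiles of the next level, and the $j$-th has length $\asymp|I|/\min(j,k+1-j)^2$. Hence $r_{n+1}\asymp r_n$ and $I_{n+L}\le I_n/2$, and $T^{q_n}$ moves $x$ by a distance $\asymp I_{n+1}(x)$ modulo $1$.

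\item[(B2)] \emph{Pseudo-Siegel and Pseudo-Bubble Bounds} (\S4.2). The hoglet $\mathcal B=\overline{f^{-1}(H)\setminus H}$ lifts to a set of diameter $\asymp1$ in a universal cone $\K_{\tau_0}$. The Riemann map of $\Omega$, restricted to the outside of the pseudo-Siegel disk, extends to a uniformly quasiconformal map of the sphere. In particular, it is uniformly quasisymmetric on $\mathcal B\cup\{f^{[n]}(c)\}_n$. Also $\rho_{n+1}\asymp\rho_n$, $\rho_{n+L}\le\rho_n/2$, and $|v_{-q_n}-v_0|\asymp\rho_n^2$.

\item[(B3)] \emph{Sectorial Bounds} (\S4.3). The Jordan domain $S^n$ contains $D(v_0,\epsilon\rho_n^2)$. It meets $H$ in a fundamental sector for $f^{[n-1]}$ bounded by two internal rays. The rest of its boundary consists of two arcs of level $n$ size in primary hoglets and a geodesic. By the size and angular control of primary hoglets,
\[
\Pi(B^\sv_{n+L})\subset S^n\setminus H\subset\Pi(B^\sv_{n-L}),
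\]
and, up to gluing, $S^n$ contains a strip of height $\epsilon I_n(\sv)$ over its base. The internal ray of $H(\Ren^nf)$ that ends at the critical value is a uniform quasiarc.

\item[(B4)] \emph{Compactness} (\S4.3--4.4). Towers form a compact space, and each $f_n$ is defined on a definite neighborhood of $H_n$. For fixed $n$, the objects $\phi_n$, $\Ren^nf_\theta$ and its Mother Hedgehog depend continuously on $\theta$. They have unique limits when the combinatorics of $\theta$ converges.

\item[(B5)] \emph{Affine Rigidity} (\S1.3, \S6.1, \S6.5). After passing to a subsequence, rescalings about $v_0$ at levels $n_k\to\infty$ converge to a neutral cascade. The rescaled precritical points converge in external coordinates to a dense subset of $\R$. Cascades with the same combinatorics are affinely conjugate.
\end{itemize}

We record three consequences. First, for fixed $\tau$,
\begin{equation}\label{eq:cone}
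|\Pi z-c|\asymp\dist(\Pi z,H)\asymp\rho_n\qquad\text{if }z\in\K_\tau\text{ and }|z|\asymp r_n .
\end{equation}
For points of the hoglet, $|\Pi z-c|\asymp\rho_n$ by quasisymmetry. A ball of large universal radius about such a point contains hoglet points whose distance to $c$ differs by a factor $2$. The Koebe theorem then gives the estimate for $\dist(\Pi z,H)$. Every point of the cone at bounded height is within bounded distance of the hoglet, so the general case follows.

Second, inverse branches of $f$ omit the hoglet. Hence $\|Df\|\ge1$ everywhere, and $\|Df\|\ge1+\epsilon$ within any bounded distance of the hoglet.

Third, by (B2) and reflection, $T$ extends univalently to $D(x,\tau_1\dist(x,\Z))$ for a universal $\tau_1$. The Koebe theorem for $T$ and for its inverse gives
\begin{equation}\label{eq:step}
T'(x)\dist(x,\Z)\asymp\dist(Tx,\sv+\Z).
\end{equation}
For a smaller universal $\tau_2$, the map $T$ is therefore injective modulo $1$ on the \emph{principal region} $\HH\setminus\K_{\tau_2}$. It carries the angle seen from $\Z$ to a comparable angle seen from $\sv+\Z$.

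\subsection{Levels}

\begin{lemma}[Landing]\label{lem:land}
Let $t\ge0$ be the first time that $T^t(x)$ is within combinatorial distance $10\ell_{n-1}$ of $\Z$. For $j\le t$, the map $T^j$ extends univalently to $D(x,\epsilon I_n(x))$, with $|(T^j)'|\asymp I_n(T^jx)/I_n(x)$. The same holds for $T^{-j}$ until the backward orbit comes equally close to $\sv+\Z$.
\end{lemma}

\begin{proof}
The interval of combinatorial radius $10\ell_{n-1}$ about $x$ is mapped diffeomorphically by $T^j$. It and its image consist of boundedly many comparable tiles. Apply the Koebe theorem to the inverse branch. The backward case is the same.
\end{proof}

Define $\lev z=\max\{n:I_n(x)\ge y\}$, and $\lev z=0$ if there is no such $n$. By (B1), the level changes by a bounded amount over a bounded hyperbolic distance. If $z\in\K_\tau$ and $|z|\asymp r_n$, then $\lev z=n+O(1)$.

\begin{lemma}[Levels along an orbit]\label{lem:lev}
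Let $\tau$ be sufficiently small, and let $z_0,z_1,\dots$ be an orbit in $\Omega$.
\begin{enumerate}
\item If $z_0,\dots,z_{t-1}\notin\K_\tau$, then $|\lev z_t-\lev z_0|\le L$.
\item If $z_0\in\K_\tau$, then $\lev z_1\ge\lev z_0-L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=\lev z_0-L$, and call $y/I_n(x)$ the relative height. For large $L$ it is at most a small constant $\epsilon$ at $z_0$. By Lemma \ref{lem:land}, it stays $O(\epsilon)$ until the orbit lands within boundedly many tiles of $0$. If the landing point is outside $\K_\tau$, then by \eqref{eq:step} its image has relative height $O(\tau)\le\epsilon$, and we repeat. Thus $\lev z_t\ge n$.

The reverse inequality follows in the same way, going backward from $z_t$. Here the injectivity of $T$ on the principal region ensures that the real pullback follows the given orbit.

For (2), if $z_0$ has level $k$, then \eqref{eq:cone} and (B3) place $z_1$ in $S^{k-L}$.
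\end{proof}

\subsection{Non-linearity}

\begin{lemma}\label{lem:nonlin}
For all $\tau,Y>0$ there is $R$ with the following property. For every $z\in\K_\tau$ with $y\le Y$ there are $p\ge1$ and univalent maps $\mathsf a,\mathsf b$ from $\D$ into the ball of radius $R$ about $z$, with hyperbolic derivatives at least $1/R$ at $0$, such that
\[
f^{p+1}(\Pi\,\mathsf a(\zeta))=f(\Pi\,\mathsf b(\zeta^2)).
\]
Up to time $p$, the orbit of $\mathsf a(\zeta)$ visits $\K_\tau$ at most twice, and only at levels $\ge\lev z-R$.
\end{lemma}

\begin{proof}
Let $j=\max(\lev z,n_0)$, $q=q_j$, and $S=S^{j+L}$ with $L$ large. The map $f^q$ is univalent on $S$. Indeed, $S\cap H$ contains no critical point of $f^q$, and $S\setminus H$ follows the real line at relative height $O(\lambda^L)$, as in Lemma \ref{lem:land}. The domain $f^{-1}(S)$ is simply connected and contains no critical value of $f^{q-1}$. So the branch of $f^{-(q-1)}$ sending $c$ to $v_{-q}$ is univalent on it.

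Choose $\epsilon$ so small that $D(v_0,\epsilon^2\rho_j^2)\subset S$. By \eqref{eq:cone}, \eqref{eq:step} and (B3), the part of $D(c,\epsilon\rho_j)$ in $\Omega$ also has small relative height. Thus the intermediate images of both disks under the two univalent maps avoid $\K_\tau$. Follow a point at definite height above $0$ or $\sv$ and apply \eqref{eq:cone}. This shows that the images of the two disks have size $\asymp\rho_j^2$.

The points $v_{\pm q}$ have preimages on the hoglet at distance $\asymp\rho_j$ from $c$, and hence from $H$. Let $\iota$ denote the corresponding branches of $f^{-1}$. After decreasing $\epsilon$, put $p=2q$ and
\[
\Pi\,\mathsf a(\zeta)=\iota f^{-(q-1)}(c+\epsilon\rho_j\zeta),\qquad
\Pi\,\mathsf b(\zeta)=\iota f^{q}(v_0+\epsilon^2\rho_j^2\zeta).
\]
The identity follows from $f(z)=v_0+(z-c)^2$. The cone can be visited only at times $0$ and $q$.
\end{proof}

\section{Inflexibility}\label{sec:infl}

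This section proves the linear estimate, Theorem \ref{thm:green}. In near-parabolic regions the dynamics is almost linear over many consecutive scales, so it is not uniformly twisting in the sense of \cite{McM96}. We therefore count the non-linear scales separately at each point.

\subsection{A martingale inequality}
Let $Q_0$ be a square, scaled to have side $1$. Write $\ell(Q)$ for the side of a dyadic subsquare $Q$, and $\langle\cdot\rangle_Q$ for the mean over $Q$.

\begin{lemma}\label{lem:mart}
For every $M$ there are $\kappa,C>0$ with the following property. Let $\mu\in L^\infty(Q_0)$. Suppose that some dyadic squares are marked, and that each marked $Q$ carries a function $b_Q$ with
\[
\langle b_Q\rangle_Q=1,\qquad \Lip(b_Q)\le M/\ell(Q),\qquad|\langle\mu b_Q\rangle_Q|\le e_Q .
\]
Put $w=e^{-\kappa N}$, where $N(z)$ counts the marked squares containing $z$ and $N(Q)$ counts those strictly containing $Q$. Then every Lipschitz function $b$ satisfies
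\[
\Big|\int\mu b\Big|^2\le C\big(\|b\|_\infty+\Lip(b)\big)^2\Big(\int w|\mu|^2+\sum_{Q\text{ marked}}w(Q)e_Q^2|Q|\Big).
\]
\end{lemma}

\begin{proof}
Let $\mu_j$ be the conditional expectation of $\mu$ on generation $j$, and let $\Delta_j=\mu_{j+1}-\mu_j$. Let $w_j=w(Q)$ on each square $Q$ of generation $j$. The function $w_{j+1}$ is constant on squares of generation $j$, so
\[
\int w_{j+1}|\mu_{j+1}|^2=\int w_{j+1}|\mu_j|^2+\int w_{j+1}|\Delta_j|^2 .
\]
Summing over $j$ and writing $S=\sum_j\int w_{j+1}|\Delta_j|^2$, we get
\begin{equation}\label{eq:energy}
|\mu_0|^2+S=\int w|\mu|^2+(1-e^{-\kappa})\sum_{Q\text{ marked}}w(Q)|\langle\mu\rangle_Q|^2|Q|.
\end{equation}
Let $Q$ be marked of generation $i$. The $j$-th martingale difference of $b_Q$ is $O(M2^{i-j})$. Expanding $\langle\mu b_Q\rangle_Q$ in martingale differences gives
\[
|\langle\mu\rangle_Q|^2\le2e_Q^2+CM^2\sum_{j\ge i}2^{i-j}\langle|\Delta_j|^2\rangle_Q .
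\]
On $Q$ we have $w(Q)\le e^{\kappa(j+1-i)}w_{j+1}$. If $e^\kappa\le3/2$, the sum in \eqref{eq:energy} is therefore at most $2\sum w(Q)e_Q^2|Q|+CM^2S$. For small $\kappa$, the term with $S$ is absorbed on the left. The same expansion bounds $|\int\mu b|^2$ by a multiple of
\[
|\mu_0|^2+\sum_j2^{-j}\int|\Delta_j|^2\le C(|\mu_0|^2+S).\qedhere
\]
\end{proof}

\subsection{Pullbacks of a source in the cone}

\begin{theorem}\label{thm:green}
Fix $\tau>0$ and $Y\ge1$, and put $\K=\K_\tau\cap\{y\le Y\}$. There are $C,\kappa>0$, depending only on $\tau$ and $Y$, with the following property. Let $n\le\infty$, and let $\sigma$ be a Beltrami differential with $|\sigma|\le1$ that vanishes outside $\K\cap\{\lev\le n\}$. For $0<\beta<1$ put $\mu_\beta=\sum_{k\ge0}\beta^k(f^k)^*\sigma$. If $b$ is supported in $D(z_*,y_*/100)$, then
\begin{equation}\label{eq:weak}
\Big|\int\mu_\beta b\Big|\le Cy_*^3\Lip(b)\,e^{-\kappa(\lev z_*-n)_+}.
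\end{equation}
Consequently, every integrable holomorphic quadratic differential $\sq$ on $\HH$ or on $\Omega$ satisfies
\begin{equation}\label{eq:green}
\Big|\int\mu_\beta\sq\Big|\le C\int e^{-\kappa(\lev-n)_+}|\sq| .
\end{equation}
\end{theorem}

\begin{proof}
A Whitney partition of unity and Cauchy estimates reduce \eqref{eq:green} to \eqref{eq:weak}.

\smallskip
\emph{Step 1: thick times.} Choose a truncated cone $\K'$, of small angle, that contains the $1$-neighborhood of $\K$. The \emph{thick times} $t_1<t_2<\cdots$ of $z$ are the times of its visits to $\K'$. Their \emph{scales} are $d_i=y/\|Df^{t_i}(z)\|$, and $d_{i+1}\le(1-\epsilon)d_i$. By Lemma \ref{lem:lev}, the level drops by a bounded amount from one thick time to the next. So, for a suitable $C$, an orbit starting near $z_*$ needs at least
\[
N_0=(\lev z_*-n)/C-C
\]
thick times to reach a level $\le n+O(1)$. If $z$ has $\nu(z)$ thick times, then $|\mu_\beta(z)|\le\nu(z)$, and $\mu_\beta(z)=0$ unless $\nu(z)\ge N_0$.

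\smallskip
\emph{Step 2: test functions.} Let $t=t_i$, and let $\Gamma$ be the inverse branch taking $z_t$ to $z$. Apply Lemma \ref{lem:nonlin} at $z_t$, restrict to $|\zeta|<1/2$, and define $G$ by $G(\Gamma\mathsf a(\zeta))=\Gamma\mathsf b(\zeta^2)$. Since $f^{t+1}\circ G=f^{t+p+1}$,
\[
|\mu_\beta-\beta^pG^*\mu_\beta|\le E .
\]
Here $E$ is the maximal number of visits to $\supp\sigma$ made by the two orbits before they merge.

The derivative $G'$ has a simple zero. By the Koebe theorem there is a disk of radius $\asymp d_i$ on which $G$ is univalent, $|G'|\asymp1$, and $\operatorname{Re}(\overline{G'}/G')\le0$. Let $b_0\ge0$ be a standard bump function on it, and put
\[
b_1=b_0-\beta^p\,(b_0/G'^2)\circ G^{-1}.
\]
Changing variables gives $\operatorname{Re}\int b_1\ge\int b_0\asymp d_i^2$ and $|\int\mu_\beta b_1|\le E\int b_0$. Moreover, $\Lip(b_1)\le C/d_i$, and $b_1$ is supported in $D(z,R_1d_i)$ for a constant $R_1$.

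\smallskip
\emph{Step 3: marked squares.} Let $Q_0$ be a square of side $y_*/10$ that contains the support of $b$. We choose its position uniformly at random in a square of side $y_*/40$ of such positions. Mark a dyadic square $Q$ if $D(z,R_1d_i)\subset Q$ and $\ell(Q)\le8R_1d_i$ for some $z$ and $i$. Step 2 provides $b_Q$, with bounded $M$ and $e_Q\le CE$.

For $z'\in Q$, let $\nu(z',Q)$ be the number of thick times of $z'$ with scale at least $\ell(Q)/C$. We claim that
\begin{equation}\label{eq:err}
E\le C\big(1+\nu(z',Q)\big),\qquad E=0\ \text{ unless }\ \nu(z',Q)\ge N_0 .
\end{equation}
Let $t^*$ be the last time $s\le t$ at which $\|Df^{t-s}(z_s)\|$ exceeds a large constant. For $s\le t^*$, the map $f^s$ is univalent on $Q$ with bounded distortion, and $f^s(Q)$ has diameter at most $1$. A visit to $\supp\sigma$ at such a time is therefore counted by $\nu(z',Q)$. After $t^*$, the total expansion up to time $t$ is bounded. So $z_s$ comes within a given bounded distance of $\K'$ only boundedly many times. At most two further visits occur after $t$. This proves the first claim.

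If $E\neq0$, then some $z_s$ with $s\le t$ has level $\le n+O(1)$. Since only boundedly many thick times follow $t^*$, we may take $s\le t^*$. Then $z'_s$ also has level $\le n+O(1)$, and the second claim follows from Step 1. If $t^*$ does not exist, then $E$ is bounded, and $E\ne0$ forces $N_0\le0$.

\smallskip
\emph{Step 4: averaging over the grid.} Fix $z$. For each $i$, take the generation whose side lies in $[4R_1d_i,8R_1d_i)$. The square of this generation containing $z$ is marked whenever $z$ lies in its concentric square of half the side. Beyond the second generation, this event has probability $1/4$. These events are independent for generations that differ by at least $2$, because they depend on different binary digits. So if $w_i(z)$ is the weight produced by the first $i$ thick times, its expectation is at most $Ce^{-\kappa'i}$ with $\kappa'>0$ definite.

Group the marked squares containing $z$ according to the value $i=\nu(z,Q)$. Within a group, the weights $w(Q)$ form a geometric sequence starting below $Cw_i(z)$. By Step 1 and \eqref{eq:err}, the expectation of the last factor in Lemma \ref{lem:mart} is at most
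\[
C\sum_{i\ge(N_0)_+}(1+i)^2e^{-\kappa'i}.
\]
This proves \eqref{eq:weak}.
\end{proof}

\section{A conjugacy outside the cone}\label{sec:conj}

We now compare $f=f_\theta$ with $g=f_{\theta'}$, where $\theta'_m=\theta$. Primes denote objects attached to $g$. Level $n$ of $f$ corresponds to level $m+n$ of $g$, and all constants are independent of $m$. The goal is Proposition \ref{prop:conj}.

\subsection{The real conjugacy}\label{ss:real}
For $P=k\theta+l\in\Z+\theta\Z$, let $T^P$ be the lift of $T^k$ that translates $\vartheta$ by $P$. We call $k$ the \emph{time} of $P$. The numbers $P_j=\ell_{j-1}\theta_j$ have time $q_j$, and any two consecutive ones form a basis of the lattice. Multiplication by $s=\ell'_{m-1}$ sends $P_j$ to $P'_{m+j}$. Hence
\[
\varphi=\vartheta'^{-1}\circ(s\vartheta)
\]
is an increasing homeomorphism of $\R$ that fixes $0$ and conjugates $T^P$ to $T'^{sP}$.

If $P=aP_j+bP_{j+1}$ and $0<|P|<\ell_j$, then $|a|<1+|b|/2$. Thus $b\ne0$ and $|a|\le|b|$, so
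\begin{equation}\label{eq:sign}
\text{the times of $P$ and of $sP$ both have the sign of $b$.}
\end{equation}
Let $J=\{|\vartheta|<\ell_0/2\}$, and suppose that $I$ and $T^P(I)$ lie in $J$, with $P$ of positive time. The critical points of $T^P$ in $I$ are the points $T^{-R}(0)$ for which $R$ has non-negative time and $P-R$ has positive time. By \eqref{eq:sign}, $\varphi$ maps them onto the critical points of $T'^{sP}$ in $\varphi(I)$.

Put
\[
\omega_n=\sup_{|x|\le r\le r_n}\left|\frac{\varphi(x)}{\varphi(r)}-\frac xr\right| .
\]

\begin{lemma}\label{lem:qual}
We have $\omega_n\to0$, uniformly over all pairs $f,g$.
\end{lemma}

\begin{proof}
Take any sequence of pairs and any levels $j\to\infty$. After passing to a subsequence, the rescalings of $f$ at level $j$ and of $g$ at level $m+j$ converge to cascades with the same combinatorics. By (B5), the monotone map $\varphi^\sv=T'\circ\varphi\circ T^{-1}$, rescaled about $\sv$ at level $j$, converges locally uniformly to a linear map.

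The branch $\Gamma=T^{-(q_j-1)}$ sends $0$ to a point within boundedly many level $j$ tiles of $\sv$. It satisfies $\varphi^\sv\circ\Gamma=\Gamma'\circ\varphi$ for the corresponding branch $\Gamma'$. By the Koebe theorem, $\Gamma$ and $\Gamma'$ are affine up to a relative error $O(\lambda^L)$ at level $j+L$. The image of the level $j+L$ interval has relative size bounded below in terms of $L$. Hence $\varphi$ is linear at level $j+L$ up to an error $O(\lambda^L)+o(1)$, and $L$ is arbitrary.
\end{proof}

\subsection{Passages}\label{ss:pass}
We choose a large constant $A$, then $M_1=CA$, and then $\tau\ll1/M_1$. All three are universal.

A \emph{passage} is an orbit segment from $z$ to $z'=T^P(z)$, with all points but the last in the principal region, such that $T^P$ is univalent on $D(x,Ay)$ and the real traces of this disk and of its image lie in $J$. Let $\Gamma$ be its inverse branch. By \S\ref{ss:real}, there is a corresponding branch $\Gamma'\colon\HH\to\HH$ of $T'^{-sP}$, which is real on the $\varphi$-image of the trace at $z'$.

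Consider an orbit segment that starts and ends near $0$ at deep levels and avoids $\K_{3\tau}$ before its last point. By \eqref{eq:step} and Lemma \ref{lem:land}, applied at a fixed level, it is a concatenation of passages. The composition of their branches $\Gamma'$ does not depend on the decomposition. Indeed, a passage may be cut whenever it lies over $J$, and the resulting branches agree on a real interval.

Let $\mathrm{Per}$ be the set of periodic points whose orbits avoid $\K_{3\tau}$. Since $T$ is injective on the principal region, two orbit segments that avoid $\K_{3\tau}$ and end at distance less than $2$ are pulled back by the same inverse branches. These branches are strict contractions. Hence distinct points of $\mathrm{Per}$ are at distance at least $2$.

Choose a smooth periodic function $\psi\colon\HH\to[0,1]$ with bounded hyperbolic gradient as follows. It equals $1$ on $\K_\tau$ and on the balls of radius $1/10$ about the points of $\mathrm{Per}\cap\K_{\tau/4}$. It is supported in the union of $\K_{\tau/2}$ and the concentric balls of radius $1/5$. The \emph{core} is the interior of $\{\psi=1\}$, and the \emph{collar} is the rest of $\supp\psi$. Then $\supp\psi\subset\K_{\tau/8}$, and the collar is at distance at least $1/10$ from $\mathrm{Per}$.

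\begin{lemma}[Separation]\label{lem:sep}
Follow the orbit of a collar point $z_0$ until it enters the core. Its points are at mutual distance at least a universal $\epsilon_0>0$.
\end{lemma}

\begin{proof}
If $d(z_i,z_{i+p})<\epsilon_0$, then pulling back gives $d(z_0,z_p)<\epsilon_0$. The branch taking $z_p$ to $z_0$ contracts the ball of radius $2$ about $z_p$ by a definite factor, because $z_0$ is within bounded distance of the hoglet. So it has a fixed point within $C\epsilon_0$ of $z_0$. The orbit of this point stays within $C\epsilon_0$ of that of $z_0$, so it belongs to $\mathrm{Per}$. This is impossible for small $\epsilon_0$.
\end{proof}

\begin{lemma}[Bounded complexity]\label{lem:pieces}
There is a universal $\tau'<\tau/8$ with the following property. Every collar point of sufficiently deep level reaches the core after a bounded number of passages, whose endpoints are the successive visits to $\K_{\tau'}$.
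\end{lemma}

\begin{proof}
By Lemma \ref{lem:lev}, the level varies by a bounded amount before the core is reached. So, for any fixed $\tau'$, Lemma \ref{lem:sep} bounds the number of visits to $\K_{\tau'}$. It remains to choose $\tau'$ so that from each such visit $w$ outside the core, a passage leads back to $\K_{\tau'}$.

Let $z=T(w)$. By \eqref{eq:step}, it suffices to control the iterates of $D=D(x,CAy)$. Let $n$ be the deepest level with $I_n(x)\ge M_1y$, and scale so that $I_n(x)=1$. Let $M_2$ be a large constant, chosen below.

If $y\ge1/M_2$, Lemma \ref{lem:land} at level $n$ applies to $D$. The landing point has height $\asymp yr_n$ and modulus $O(r_n)$, so its angle is at least $1/(CM_2)$.

Suppose that $y<1/M_2$. Let $F$ be the lift of $T^{q_n}$ with small displacement $X=F-\mathrm{id}$. Then
\[
|X(x)|\asymp I_{n+1}(x)<M_1y .
\]
By (B1), the subtiles of length at most a small $\eta$ lie in an interval $I_\eta$ of length $O(\sqrt\eta)$, at a definite distance from the ends of the tile. As in Lemma \ref{lem:land}, $F$ is univalent with bounded distortion on a definite complex neighborhood of $I_\eta$. Since $X$ has no real zeros, $|X'|\le C\sqrt{|X|}$ on $I_\eta$.

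For large $M_2$, the orbit from $z$ to $F(z)$ has angles below $\tau/8$, and so it avoids the core. Lemma \ref{lem:sep} gives
\[
\epsilon_0y/2\le|F(z)-z|\le|X(x)|+C\sqrt{|X(x)|}\,y+Cy^2 .
\]
Hence $|X(x)|\ge\epsilon_0y/4$, and $D\subset\hat D=D(x,R|X(x)|)$ with $R=CA/\epsilon_0$.

Let $x_k$ be the first of the points $x_i=F^i(x)$ to leave $I_\eta$. Then $\sum_{i<k}|X(x_i)|=O(\sqrt\eta)$. We use the Denjoy--Schwartz induction. If $F^i$ has distortion at most $2$ on $\hat D$, then $F^i(\hat D)$ has diameter at most $4R|X(x_i)|$. The sum of these diameters is $O(R\sqrt\eta)$. So for small $\eta$, the distortion stays at most $2$ for all $i\le k$.

At the exit, $|X(x_k)|\asymp\eta$. The height of $F^k(z)$ therefore lies between $\eta/(CM_1)$ and $C\eta/\epsilon_0$. For small $\eta$, Lemma \ref{lem:land} at level $n$ applies to $F^k(D)$, and the landing angle is at least $\eta/(CM_1)$. We choose $\eta$, then $M_2$, and then $\tau'$.
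\end{proof}

\subsection{Construction of the conjugacy}
Let $a(r)$ be a smoothing of $\varphi(r)/r$ on dyadic scales. For $r\le r_{n+L}$ we have $|ra'(r)|\le C\omega_na(r)$. Put $\Phi_0(z)=a(|z|)z$.

\begin{proposition}\label{prop:conj}
For a universal $n_1$, there is a quasiregular map $\Phi\colon B_{n_1}\to\HH$ with continuous boundary values $\varphi$ and the following properties.
\begin{enumerate}
\item If $\lev z\ge n+L$, then $|\mu_\Phi(z)|\le C\omega_n^{9/10}$.
\item If a passage in $B_{n_1}$ avoids $\supp\psi$ before its last point, then $\Phi\circ\Gamma=\Gamma'\circ\Phi$ near that point.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:qual} and \ref{lem:lev}, we may assume that $\omega_n$ is small at all levels that occur.

\smallskip
\emph{Step 1: corresponding branches are close.} Consider a passage from $z$ to $z'$ with both points in $\K_{\tau'}$, at levels at least $n+L$. Put
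\[
\widetilde\Gamma(\zeta)=\Gamma'\big(a(|z'|)\zeta\big)\big/a(|z|).
\]
By the Koebe theorem, $\Gamma$ and $\widetilde\Gamma$ are univalent on $D(x',Ay'/C)$ and differ there by $O(y)$. On the real diameter, $\Gamma'\circ\varphi=\varphi\circ\Gamma$ gives $|\widetilde\Gamma-\Gamma|\le C\omega_ny$. For large $A$, this diameter has harmonic measure at least $9/10$ from all points of $D(z',y'/2)$. The two-constants theorem gives
\begin{equation}\label{eq:mismatch}
|\widetilde\Gamma-\Gamma|\le C\omega_n^{9/10}y\qquad\text{on }D(z',y'/2).
\end{equation}

\smallskip
\emph{Step 2: definition.} Put $\Phi=\Phi_0$ on the core. For any other $z$, let $z'$ be its next visit to $\supp\psi$, and put
\begin{equation}\label{eq:def}
\Phi(z)=\psi(z)\Phi_0(z)+(1-\psi(z))\,\Gamma'(\Phi(z')).
\end{equation}
By Lemma \ref{lem:pieces}, the recursion stops after boundedly many steps. Formula \eqref{eq:def} remains valid near $z$ with the same branch. Indeed, if the endpoint moves off the support, then $\psi=0$ there and the branches compose. Thus $\Phi$ is smooth where it is defined, and (2) holds.

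On the core, $\Phi/a(|z|)$ is $O(\omega_n)$-close to the identity in the $C^1$ norm at scale $|z|$. Go backward along the passages of Lemma \ref{lem:pieces}. By \eqref{eq:mismatch} and Cauchy estimates, each passage multiplies this error by a bounded factor and adds $O(\omega_n^{9/10})$. The same is true of the interpolation \eqref{eq:def}. This proves (1) on $\supp\psi$, and shows that $\Phi$ takes values in $\HH$. At other points, $\mu_\Phi$ is a conformal pullback from the next visit, so (1) follows from Lemma \ref{lem:lev}.

\smallskip
\emph{Step 3: boundary values and removability.} Since $\theta$ is eventually golden mean, $I_{n+1}\asymp I_n$ for all sufficiently large $n$. For points sufficiently close to $\R$, the first case in the proof of Lemma \ref{lem:pieces} then applies with $M_2=CM_1$. Because $\tau\ll1/M_1$, such a point $z$ reaches the core in a single passage.

If $z\notin\supp\psi$, cut this passage at the first visit $z'$ to $\supp\psi$. The point $\Phi(z')$ lies in a bounded hyperbolic neighborhood of the real interval on which $\Gamma'$ is defined. By the Schwarz lemma, $\Phi(z)$ lies in a bounded hyperbolic neighborhood of $\varphi([x-Ay,x+Ay])$. This gives the boundary values, which are immediate for $z\in\supp\psi$.

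It also follows that orbits which never meet $\supp\psi$ stay in a compact subset of $\HH/\Z$. There $T$ is uniformly expanding, and nearby points have the same inverse branches. So any two such orbits are eventually a fixed distance apart, and there are only finitely many of them. These points are removable, since $\Phi$ is quasiregular with values in $\HH$.
\end{proof}

\section{Exponential convergence}\label{sec:exp}

We lift the conjugacy through the critical point and compare the lift with $\Phi$. Together with Theorem \ref{thm:green}, this gives \eqref{eq:rec}. Theorems \ref{A} and \ref{B} are proved in \S\ref{ss:proofAB}.

\subsection{Lifting through the critical point}\label{ss:lift}
We use the following straightening. Let $\Psi\colon B_n\to\HH$ be quasiregular, with boundary values $\varphi$ and $|\mu_\Psi|\le\delta$ small. Let $w$ be a real-symmetric quasiconformal map of $\C$ fixing $0$, with $|\mu_w|\le\delta$ and $\mu_w=\mu_\Psi$ on $B_n$. By reflection, $\Psi=\chi\circ w$ with $\chi$ holomorphic and typically real. Normalized typically real functions form a compact family \cite[\S2.6]{Dur83}, so $\chi$ is univalent on a disk of definite relative size.

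By the Koebe theorem, $\chi$ is linear up to a relative error $O(\lambda^{k-n})$ at level $k\ge n+L$. If also $\omega_n\le\delta$, the standard estimates for $w$ give, for $r\le r_k$,
\begin{equation}\label{eq:str}
\sup_{|z|\le2r}\frac{|\Psi(z)/a(r)-z|}{r}+\Big(\frac1{r^2}\int_{|z|\le2r}\Big|\frac{\partial\Psi}{a(r)}-1\Big|^2\Big)^{1/2}\le C(\delta+\lambda^{k-n}).
\end{equation}
After increasing $n_1$, we may assume that $\Phi$ is injective.

Fix $j=n_1+L$. Pull $\Phi$ back by $T^{q_j-1}$ and the corresponding iterate of $T'$. This gives a map $\Phi^\sv$ on a half-disk about $\sv$, with boundary values $\varphi^\sv$. By Proposition \ref{prop:conj}(2), $\Phi^\sv\circ T=T'\circ\Phi$ near $0$ outside $\supp\psi$.

On a fixed deeper sector $S=S^{j+L}$, define $h$ as follows. On $S\setminus H$, put $h=\Pi'\circ\Phi^\sv\circ\Pi^{-1}$. On $S\cap H$, let $h$ be $\zeta\mapsto\zeta^s$ in the linearizing coordinates that send the critical values to $1$. The two definitions agree on $\partial H$, which is removable. So $h$ is a quasiconformal embedding, conformal on $S\cap Z$.

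Let $h_1$ be the lift with $g\circ h_1=h\circ f$ on $f^{-1}(S)$ that sends $H$ into $H'$. It sends the hoglet into the hoglet and $\Omega$ into $\Omega'$. By \eqref{eq:cone}, \eqref{eq:step} and (B3), the map $\Phi_1=\Pi'^{-1}\circ h_1\circ\Pi$ is defined on a half-disk $B_{n_2}$, with $n_2$ universal. It has boundary values $\varphi$. On the principal region it equals $T'^{-1}\circ\Phi^\sv\circ T$, by continuation from $\R$. Hence
\begin{equation}\label{eq:agree}
\Phi_1=\Phi\qquad\text{outside }\supp\psi .
\end{equation}

\subsection{The quadratic estimate}

\begin{proposition}\label{prop:decay}
Inequality \eqref{eq:rec} holds for $j\ge n\ge n_2$. Consequently, $\omega_n\le C\lambda^n$ for $n\ge n_2$.
\end{proposition}

\begin{proof}
We may assume that $j-n$ is large. Put $\delta=C\omega_n^{9/10}$ and $k=\lfloor(j+n)/2\rfloor$.

Define a Beltrami differential $\mu$ on $\Omega$ as follows. If the first visit of $z$ to $\supp\psi$ lies in $B_{n+L}$, pull $\mu_\Phi$ back along the orbit. Put $\mu=0$ at all other points and on $H$. Then $|\mu|\le\delta$. The defect $\sigma=\mu-f^*\mu$ vanishes outside $\supp\psi$ and above a universal height $Y$. By Lemma \ref{lem:lev} and Proposition \ref{prop:conj}, on a half-disk $B_{n+O(1)}$ we have
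\[
\mu=\mu_\Phi,\qquad f^*\mu=\mu_{\Phi_1}.
\]

Fix $|x|\le r\le r_j$, and put
\[
\sq(\zeta)=\frac{x(x-r)}{r\,\zeta(\zeta-r)(\zeta-x)} .
\]
Straighten $\Phi$ using $\mu$, and apply the variational formula for the Beltrami equation. This gives
\begin{equation}\label{eq:var}
\left|\frac{\varphi(x)}{\varphi(r)}-\frac xr\right|\le\Big|\int_\HH\mu\sq\Big|+C\delta^2+C\lambda^{j-n}.
\end{equation}
The differential $\sq$ has bounded mass, and its mass outside $B_i$ is $O(\lambda^{j-i})$.

Let $\mathsf P_\beta=\sum_{i\ge0}\beta^if^i_*\Pi_*\sq$, a holomorphic quadratic differential on $\Omega$. Let $\K=\K_{\tau/20}\cap\{y\le2Y\}$, taken modulo $1$. By duality, Theorem \ref{thm:green} gives
\begin{equation}\label{eq:dual}
\int_\K|\mathsf P_\beta|\le C,\qquad\int_{\K\setminus B_{k+L}}|\mathsf P_\beta|\le C\lambda^{j-k}.
\end{equation}
Almost every orbit falls into $Z$ or escapes to infinity, so $(f^i)^*\mu\to0$ almost everywhere. Hence
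\[
\int\mu\sq=\lim_{\beta\to1}\int\sigma\,\mathsf P_\beta .
\]

Let $\eta(|z|)$ be a smooth cutoff that equals $1$ for $|z|\le r_k/2$ and $0$ for $|z|\ge r_k$. The contribution of $(1-\eta)\sigma$ is $O(\lambda^{j-k})$ by \eqref{eq:dual}. On the support of $\eta$, with $a=a(|z|)$, we have
\[
\sigma=\frac{\dbar(\Phi-\Phi_1)}{a}+\mu_\Phi\Big(1-\frac{\partial\Phi}a\Big)-\mu_{\Phi_1}\Big(1-\frac{\partial\Phi_1}a\Big).
\]
By \eqref{eq:agree}, the first term and the difference of the other two vanish outside $\supp\psi$. On each dyadic annulus, the supremum of $|\mathsf P_\beta|$ over $\supp\psi$ is bounded by its mean over the neighboring part of $\K$. By \eqref{eq:str} and \eqref{eq:dual}, the last two terms contribute $O(\delta(\delta+\lambda^{k-n}))$.

Since $\mathsf P_\beta$ is holomorphic, integration by parts turns the contribution of the first term into
\[
-\int(\Phi-\Phi_1)\,\dbar(\eta/a)\,\mathsf P_\beta .
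\]
There is no boundary term at $0$, because $\mathsf P_\beta$ is integrable on $\K$. By \eqref{eq:str}, $|\Phi-\Phi_1|\le C(\delta+\lambda^{k-n})a|z|$. Also $|\dbar(1/a)|\le C\delta/(a|z|)$, and $\dbar\eta$ is supported at level $k$. So this contribution is $O(\delta(\delta+\lambda^{k-n})+\lambda^{j-k})$. Together with \eqref{eq:var}, this proves \eqref{eq:rec}.

Finally, let $\delta_i=\delta_0^{(3/2)^i}$ with $\delta_0$ small. By Lemma \ref{lem:qual}, $\omega_{N_0}\le\delta_0$ at a universal level $N_0$. By \eqref{eq:rec}, $\omega_{N_i}\le\delta_i$ implies $\omega_{N_{i+1}}\le\delta_{i+1}$, where $N_{i+1}=N_i+\lceil C\log(1/\delta_i)\rceil$. Since $N_{i+1}\le C\log(1/\delta_i)$ and $\omega_n$ is non-increasing, the decay is exponential.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofAB}

\begin{proof}[Proof of Theorem \ref{B}]
Let $h$ be the map of \S\ref{ss:lift}. By Propositions \ref{prop:conj} and \ref{prop:decay}, $|\mu_h|\le C\lambda^n$ on $S^n$. This sector contains $D(v_0,\epsilon\rho_n^2)$, and $\rho_n\ge C^{-n}$. Hence $|\mu_h(z)|\le C|z-v_0|^\alpha$.

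Move the critical values to $0$. On $D(0,r)$, factor $h$ as a conformal map composed with a global map of dilatation $O(r^\alpha)$. After decreasing $\alpha$, we see that $h(z)/z$ varies by a factor $1+O(r^\alpha)$ on $r^2\le|z|\le2r^2$. Summing over dyadic annuli gives the expansion of $h$. The estimate $|h'(0)|\asymp1$ holds because $h$ matches the critical orbits at a bounded level. The conjugacy equation holds by construction.

In the coordinates of level $n$, the map $h$ fixes $0$ and $1$, so it is $O(\lambda^n)$-close to the identity on $D(0,2)$. By the proof of Lemma \ref{lem:nonlin}, both normalized return maps are univalent and bounded on a definite disk about $0$. They differ by $O(\lambda^n)$ on the part of $H$ in this disk, which contains a continuum of definite size. The two-constants theorem gives the same bound on a smaller disk, with a larger $\lambda<1$.

If $\theta_m=\theta'_{m'}$, compare both maps with $f_{\theta_m}$ and compose. For arbitrary irrationals, approximate the common tail by eventually golden mean numbers. The conclusions pass to the limit by (B4) and the compactness of quasiconformal maps.
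\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
First take the towers $\langle\Ren^nf\rangle$ and $\langle\Ren^{m+n}g\rangle$ for the pair of Section \ref{sec:conj}. Glue $S^n\cap H$ together with the strip of height $\epsilon I_n(\sv)$ over its base. The result is a neighborhood $U$ of $H(\Ren^nf)$. The annulus $U\setminus H(\Ren^nf)$ has definite modulus, so $U$ contains a definite Euclidean neighborhood.

On $H$, the map $h$ commutes with the gluing maps. It also does so on the strip near the sides of the sector. Indeed, for small $\epsilon$ the gluing orbit follows the real line and avoids $\supp\psi$, so Proposition \ref{prop:conj}(2) applies. Since $\Phi^\sv$ is nearly linear at level $n$, it sends the strip to a strip of comparable height. Thus $h$ descends to an embedding of $U$ with dilatation $O(\lambda^n)$, which is a conjugacy on the Mother Hedgehog. This proves (1) for these towers.

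Every tower is a limit of towers $\langle\Ren^{m+n}f_{\theta'}\rangle$ with $\theta'$ eventually golden mean. By (B4), the towers of the polynomials $f_{\theta'_m}$ converge to a tower that depends only on the limiting combinatorics. Passing to the limit, we compare both $\mathbf f$ and $\mathbf g$ with this one tower. Composing proves (1).

Write the embedding in (1) as $\Lambda_n\circ w$, with $\Lambda_n$ conformal and $w$ a normalized global map. Then $w$ is $O(\lambda^n)$-close to the identity. The function $g_n\circ\Lambda_n-\Lambda_n\circ f_n$ is holomorphic and bounded on a definite neighborhood of $H_n(\mathbf f)$, and is $O(\lambda^n)$ on this continuum. The two-constants theorem gives (2), after decreasing $\epsilon$.
\end{proof}

\section{Infinitesimal hyperbolicity}\label{sec:lin}

We transplant a perturbation of $F=\Ren^nf$ to the dynamical plane of $f$, where it becomes a source in the cone. Theorem \ref{thm:green} then solves the linearized conjugacy equation. Both parts of Theorem \ref{C} concern finitely many iterates, so by continuity we may assume that $\theta$ is eventually golden mean. Constants may depend on $r$.

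\subsection{Transplantation}
Let $\xi$ be a holomorphic vector field on the $r$-neighborhood of $H(F)$, with $|\xi|\le1$ and $\xi(0)=0$. Put $q=q_{n-1}$ and $\phi=\phi_n$. Choose $U$ as in the proof of Theorem \ref{A}, inside this neighborhood.

Let $\gamma\subset U$ be the internal ray that ends at the critical value, continued by the vertical segment above $\sv$. The chart $\phi^{-1}$ continues to $U\setminus\gamma$ in two ways. They give a domain $\Sigma$ over the arc $(v_0,v_q)$ and a domain $\Sigma'$ over $(v_{-q},v_0)$, with $f^q(\Sigma')=\Sigma$.

Since the ray is a uniform quasiarc, the lifts of $\gamma$ under the exponential map are a definite distance apart. So there is a function $\chi$ on $\Sigma'\cup\Sigma$ that equals $1$ near the common side, equals $0$ near the two outer sides, and satisfies
\[
\chi+\chi\circ f^q=1\ \text{ on }\Sigma',\qquad|\nabla\chi|\le C/|z|\ \text{ in the plane of }F .
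\]
Let $\chi_1$ be a cutoff in $U$ that equals $1$ on $H(F)$ and on the lower half of the strip. Put $\tilde\xi=\chi\,\phi^*(\chi_1\xi)$, extended by zero. Since $\xi=O(z)$,
\[
\dbar\tilde\xi=\nu_0-\nu_q+\nu_* ,
\]
where all three terms are bounded. Here $\nu_0$ is supported in $\Sigma$, and $\nu_j$ denotes its pullback along $H$ by $f^j$. The term $\nu_*$ comes from $\dbar\chi_1$ and is supported at height $\asymp I_n(\sv)$ near $\sv$.

The supports of $\nu_0,\dots,\nu_{q-1}$ are disjoint, because they lie over separated arcs of $\partial H$. So $\nu=\nu_*+\sum_{j<q}\nu_j$ is bounded. It vanishes on $D(v_0,\epsilon\rho_n^2)$. The sum telescopes in
\[
\sigma=\dbar\tilde\xi+f^*\nu-\nu .
\]
What remains is $f^*\nu_*$, together with the pullbacks of the $\nu_j$ by the branch of $f^{-1}$ that leaves $H$. Since $T$ is injective on the principal region, $\sigma$ is supported in a cone of definite angle, at bounded height. By \eqref{eq:cone}, it is supported at levels at most $n+O(1)$. Thus Theorem \ref{thm:green} applies to $\sigma$.

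Let $V$ be a continuous vector field with $\dbar V=-\nu-\mu_\beta$ and $V=O(|z|)$ at infinity. Then
\[
\dbar\big(V\circ f-f'V-f'\tilde\xi\big)=-(1-\beta)f'\cdot f^*\mu_\beta .
\]
As $\beta\to1$, the right side tends to $0$ boundedly and almost everywhere, with support in a fixed compact set. So, up to a locally uniform error $o(1)$, the function in parentheses is a polynomial of degree at most $2$. After adding an affine field to $V$, it is a multiple of $\partial_\theta f$.

To find this multiple, divide by $f'X$, where $X$ is the Euler field of the linearizing coordinate, and average over an invariant circle in $Z$. The term $(f^*V-V)/X$ has mean $0$, and $\partial_\theta f/(f'X)$ has mean $2\pi i$. In linearizing coordinates $\phi$ is the power $1/\ell_{n-1}$, so $\tilde\xi/X$ has mean $\ell_{n-1}^2\xi'(0)$. Since $d\theta/d\theta_n=\ell_{n-1}^2$, we obtain
\begin{equation}\label{eq:cohom}
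V\circ f-f'V=f'\tilde\xi-\frac{\xi'(0)}{2\pi i}\,\partial_{\theta_n}f+o(1).
\end{equation}
The estimates below are uniform in $\beta$, and we omit the $o(1)$ terms.

\subsection{Proof of Theorem \ref{C}}
(1) Here $\xi'(0)=0$. By \eqref{eq:cohom},
\[
V(v_0)=0,\qquad V(v_j)=\sum_{0\le i<j}(f^{j-i})'(v_i)\,\tilde\xi(v_i).
\]
Each point $w_l$, $l\ge1$, of the critical orbit of $F$ corresponds to two visits to $\Sigma'\cup\Sigma$. They are $q$ steps apart, and their weights $\chi$ add up to $1$. Suppose that $v_j$ is close to $v_0$ and $\phi(v_j)=w_K$. By \eqref{eq:sign} for the basis $P_{n-1},P_n$, the visits of non-zero weight before time $j$ are exactly those with $l<K$. Therefore $\phi'(v_j)V(v_j)$ is the velocity of $w_K(t)$ at $t=0$.

The same sum shows that $|V(v_{q_n})|\le C\rho_n^2$. Write $v=v_{q_{n+k}}$ and $b_k=V(v)/(v-v_0)$. The Cauchy formula gives
\[
V(v_j)-b_k(v_j-v_0)=-\frac1\pi\int\dbar V(z)\,\frac{(v_j-v_0)(v_j-v)}{(z-v_0)(z-v)(z-v_j)} .
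\]
For $|v_j-v_0|=O(\rho_{n+k}^2)$, the kernel has mass $O(\rho_{n+k}^2)$. Only an exponentially small part of it lies outside $S^{n+\lfloor k/2\rfloor}$. By \eqref{eq:green}, and since $\nu$ vanishes near $v_0$, the integral is $O(\lambda^k\rho_{n+k}^2)$.

In particular, $|b_{k+1}-b_k|\le C\lambda^k$, so the $b_k$ are bounded. The chart $\phi$ is linear up to a relative error $O(\lambda^k)$ at level $n+k$. So the velocity of $w_K$ is
\[
b_k(w_K-w_0)+O(\lambda^k|w_p-w_0|).
\]
The linear term does not change the ratio in (1), and the claim follows.

(2) Take $\xi=2\pi iz$, whose size is bounded. Summing \eqref{eq:cohom} along orbits gives, on $D(v_0,\epsilon\rho_n^2)$,
\[
\partial_{\theta_n}f^{[n]}=\mathcal S-\big(V\circ f^{[n]}-(f^{[n]})'V\big).
\]
Here $\mathcal S$ collects the terms with $\tilde\xi$. At most two of them are non-zero, and $|\mathcal S|\le C\rho_n^2$. Also
\[
\partial_{\theta_n}v_0=-V(v_0),\qquad\partial_{\theta_n}v_{q_n}=\mathcal S(v_0)-V(v_{q_n}).
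\]
Hence the derivative of the normalized map $f^\#_{\theta,n}$ involves $V$ only modulo affine fields. We may therefore assume that $V(v_0)=V(v_{q_n})=0$.

Average the Cauchy formula for $V$ against a Lipschitz bump of size $\asymp\rho_n^2$ near $v_0$ or $v_{q_n}$. The averaged kernel is Lipschitz on each Whitney ball of $\Omega$, with the natural bounds. So \eqref{eq:weak} shows that these averages of $V$ are $O(\rho_n^2)$. The function $\partial_{\theta_n}f^\#_{\theta,n}$ is holomorphic, so it equals its local averages. It is therefore bounded on a definite disk. \qed

\subsection{Proof of Corollary \ref{D}}
Let $\mathbf F^{[0]}=\lim f^\#_{\theta^{(k)},n_k}$. Change the digits of $\theta^{(k)}$ after level $n_k+N$ so that the future combinatorics converges to that of $\mathbf G$. The rotation number at level $n_k$ changes by $O(\lambda^N)+o(1)$, because $\theta\mapsto-1/\theta$ is uniformly expanding. By Theorem \ref{C}(2), a limit cascade $\mathbf E$ of the new sequence satisfies $|\mathbf E^{[0]}-\mathbf F^{[0]}|\le C\lambda^N$.

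The combinatorics of $\mathbf E$ and $\mathbf G$ agree at all indices $n\ge-N$. Apply Theorem \ref{B} to discard the first $n_k-N$ digits in their generating sequences. By (B4), the two truncated sequences have the same limit. Hence $|\mathbf E^{[0]}-\mathbf G^{[0]}|\le C\lambda^N$. \qed

\begin{thebibliography}{dFdM00}

\bibitem[AL11]{AL11} A. Avila and M. Lyubich, \emph{The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes}, Publ. Math. IH\'ES 114 (2011).

\bibitem[BB11]{BB11} J. Brock and K. Bromberg, \emph{Geometric inflexibility and 3-manifolds that fiber over the circle}, J. Topol. 4 (2011).

\bibitem[dFdM00]{dFdM00} E. de Faria and W. de Melo, \emph{Rigidity of critical circle mappings II}, J. Amer. Math. Soc. 13 (2000).

\bibitem[DLi26]{DLi26} D. Dudko and W. R. Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.

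\bibitem[DLL26]{DLL} D. Dudko, W. R. Lim and M. Lyubich, \emph{Rigidity of the attractor of neutral renormalization}, arXiv:2609.37383.

\bibitem[DLS20]{DLS} D. Dudko, M. Lyubich and N. Selinger, \emph{Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters}, J. Amer. Math. Soc. 33 (2020).

\bibitem[DLy22]{DLy22} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[DLy26]{DLy26} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization. Variation I: Sector renormalization}, preprint, 2026. The results used here are stated in \cite[\S4]{DLL}.

\bibitem[Dou87]{Dou87} A. Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque 152--153 (1987).

\bibitem[Dur83]{Dur83} P. Duren, \emph{Univalent functions}, Springer, 1983.

\bibitem[IS06]{IS} H. Inou and M. Shishikura, \emph{The renormalization for parabolic fixed points and their perturbation}, manuscript, 2006.

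\bibitem[KY06]{KY06} D. Khmelev and M. Yampolsky, \emph{The rigidity problem for analytic critical circle maps}, Mosc. Math. J. 6 (2006).

\bibitem[McM96]{McM96} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, 1996.

\bibitem[McM98]{McM98} C. McMullen, \emph{Self-similarity of Siegel disks and Hausdorff dimension of Julia sets}, Acta Math. 180 (1998).

\bibitem[NTV03]{NTV03} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem[Pet96]{Pet96} C. L. Petersen, \emph{Local connectivity of some Julia sets containing a circle with an irrational rotation}, Acta Math. 177 (1996).

\bibitem[Yoc95]{Yoc95} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995).

\end{thebibliography}

\end{document}
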